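\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Minimal hyperspheres of arbitrarily large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Choi--Wang area bound has no analogue in dimension four, even for hyperspheres and under positive sectional curvature. There are explicit ellipsoids in $\R^5$, as well as positively curved metrics on $S^4$ arbitrarily $\mathcal C^{1,\alpha}$-close to the round one, each of which contains embedded minimal three-spheres of arbitrarily large volume. The same construction gives embedded minimal rational homology spheres of unbounded volume in the round $S^4$, and embedded minimal copies of $S^1\times S^2$ of unbounded volume in the standard $S^2\times S^2$.
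\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1983 H. I. Choi and A. N. Wang \cite{CW83} proved that a closed embedded minimal surface of genus $g$, in a closed simply connected three-manifold with $Ric\geq\Lambda>0$, has area at most $16\pi(g+1)/\Lambda$. This is the starting point of the compactness theorem of Choi and Schoen \cite{CS85}. Their proof combines a lower bound for the first eigenvalue, valid in every dimension, with the two-dimensional inequality of Yang and Yau \cite{YY80}. One is thus led to ask:

\medskip
\begin{center}
\textsl{In a closed four-manifold of positive Ricci curvature, is the volume of an embedded minimal hypersurface bounded in terms of its topology?}
\end{center}
\medskip

Compactness itself fails in dimension four, as the minimal hyperspheres of Hsiang \cite{Hsi83} show. Carlotto \cite{Car15} used them to prove that volume and topology together do not control the Morse index. All those examples have bounded volume, so they leave the question open. In this article we answer it in the negative, for the simplest topological type.

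\begin{theorem}\label{thm:main}
For every $a>\sqrt{5/2}$, the ellipsoid
\[
\left\{\frac{X_1^2+X_2^2}{a^2}+X_3^2+X_4^2+X_5^2=1\right\}\subset\R^5
\]
contains smooth embedded minimal hypersurfaces, diffeomorphic to $S^3$, of arbitrarily large volume. Moreover, for every $\alpha<1$, each $\mathcal C^{1,\alpha}$-neighborhood of the round metric on $S^4$ contains a smooth metric of positive sectional curvature with the same property.
\end{theorem}

We stress that the ambient metric is fixed while the volume diverges. Our method also applies to two homogeneous Einstein manifolds.

\begin{theorem}\label{thm:main2}
\begin{enumerate}
\item The round four-sphere contains smooth embedded minimal rational homology three-spheres of arbitrarily large volume.
\item The product $S^2\times S^2$ of two unit spheres contains smooth embedded minimal hypersurfaces, diffeomorphic to $S^1\times S^2$, of arbitrarily large volume.
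\end{enumerate}
\end{theorem}

In particular, the Betti numbers do not bound the volume in the round $S^4$. The examples in (1) are not simply connected, and we do not obtain unbounded volume with a fixed diffeomorphism type for the round metric.

Let us compare these statements with earlier work.
\begin{itemize}
\item Colding and Minicozzi \cite{CM99} found open sets of metrics on three-manifolds with embedded minimal tori of unbounded area. By \cite{CW83}, such metrics cannot have positive Ricci curvature.
\item Min-max theory produces minimal hypersurfaces of arbitrarily large volume, see Chodosh--Mantoulidis \cite{CM21}, but does not determine their topology.
\item The hyperspheres of \cite{Hsi83,Car15} accumulate on a singular hypersurface of finite volume. Further hyperspheres in round spheres were found by Wang--Wang--Zhou \cite{WWZ26} and by Qin--Wang--Zhou \cite{QWZ26}, who settled the remaining cases of Chern's spherical Bernstein problem. These works do not give unbounded volume in a fixed dimension. In the opposite direction, Carlotto--Li--Wang \cite{CLW24} proved finiteness below a volume threshold for generic nearly round metrics.
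\item Kapouleas--Zou \cite{KZ24} and T. Wang \cite{Wan26} constructed families in the round $S^4$ of increasing topological complexity. The latter work uses, as we do, circle actions with unequal weights.
\end{itemize}

\medskip
We now describe the construction. Throughout, $M$ is one of the manifolds
\[
S^4=\{|z|^2+|w|^2+t^2=1\},\qquad S^2\times S^2=\{|z|^2+t_1^2=|w|^2+t_2^2=1\},
\]
where $z,w\in\C$. The group $G=O(2)\times O(2)$ acts on $(z,w)$, and $\gamma$ is a smooth $G$-invariant metric of positive Ricci curvature. The principal orbits are the tori on which $zw\neq0$. We let $H_k$ be the circle of maps $(z,w)\mapsto(e^{i\alpha}z,e^{ik\alpha}w)$, and $G_k\subset G$ the group generated by $H_k$ and $(z,w)\mapsto(\bar z,\bar w)$.

\begin{definition}\label{def:adm}
Let $\mathsf C,\mathsf E\subset M$ be closed, connected, embedded, $G$-invariant minimal hypersurfaces whose intersection is a single principal orbit $\Gamma$, along which they are orthogonal. Assume that $\Gamma$ cuts them into halves $\mathsf C^\pm,\mathsf E^\pm$, each of which is a solid torus made of principal orbits and one circle orbit, its \textsl{axis}. The pair $(\mathsf C,\mathsf E)$ is \textsl{admissible} if $\mathsf C^+$ and $\mathsf C^-$ are strictly stable with Dirichlet conditions on $\Gamma$, and one of the following holds:
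\begin{itemize}
\item[(E1)] $\mathsf E$ has no nonzero $G$-invariant Jacobi field, and neither half $\mathsf E^\pm$ has one that vanishes on $\Gamma$;
\item[(E2)] $\mathsf E$ is the fixed set of an isometric involution $\sigma$ that commutes with $G$ and preserves $\mathsf C$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:glue}
Let $(\mathsf C,\mathsf E)$ be admissible and let $N\geq1$. For all large $k$ there is a closed, connected, embedded, $G_k$-invariant minimal hypersurface $\Sigma_{N,k}$ in $(M,\gamma)$, and $\Sigma_{N,k}\to\mathsf E+N\mathsf C$ as varifolds when $k\to\infty$.
\end{theorem}

We take $N$ nearby copies of $\mathsf C$ and replace each of their intersections with $\mathsf E$ by a Scherk tower of period comparable to $1/k$, swept along the orbits of $H_k$. Two facts make this work. \textsl{First}, positive Ricci curvature pulls the copies of $\mathsf C$ apart, while consecutive towers attract each other through their exponentially small tails. These forces balance at distance comparable to $(\log k)/k$. \textsl{Second}, the quotient by $H_k$ has genus zero for all $N$ and $k$, and $H_k$ acts freely on the axes contained in $\{w=0\}$. So a copy of $\mathsf C$ with both axes of this kind adds volume but no exceptional fibers.

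Desingularization by Scherk towers goes back to Kapouleas \cite{Kap97} and Traizet \cite{Tra96}, and we follow the former in solving modulo a substitute kernel. The phase-dependent interaction of towers appears in Chen--Traizet \cite{CT24}. Wiygul \cite{Wiy20} stacked arbitrarily many sheets in $S^3$ by means of catenoidal necks. Our balancing equations resemble the Jacobi--Toda system of del Pino--Kowalczyk--Wei--Yang \cite{dPKWY10}.

Section \ref{sec:prelim} contains background material. In Section \ref{sec:desing} we solve the minimal surface equation up to a finite-dimensional error, which we remove in Section \ref{sec:bal}. Theorems \ref{thm:main} and \ref{thm:main2} are proved in Section \ref{sec:top}, and Section \ref{sec:concl} lists some remarks and open problems.

\section{Preliminaries and recollections}\label{sec:prelim}

We fix an admissible pair. We write $J=\Delta+|A|^2+Ric(\nu,\nu)$ for Jacobi operators, and choose the sign of the mean curvature $H$ so that $J$ is its linearization.

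\subsection{Reduction to three dimensions}
Let $\phi=\arg z$ and $\psi=\arg w$. On the union of the principal orbits, $G$-invariance gives
\[
\gamma=\bar\gamma+f_1^2\,d\phi^2+f_2^2\,d\psi^2,
\]
where $\bar\gamma,f_1,f_2$ live on the two-dimensional orbit space. There, a $G_k$-invariant function depends only on the $G$-orbit and on
\[
\theta=k\phi-\psi\in\R/2\pi\mathbb Z,
\]
and it is even in $\theta$. Set
\[
V=\frac{f_1f_2}{(f_1f_2)(\Gamma)},\qquad \hat\gamma=V^2\bar\gamma,\qquad
\lambda=|\nabla\theta|(\Gamma)=\frac{k}{f_1(\Gamma)}+O(1/k).
\]
By \cite{HL71}, $\mathsf C$ and $\mathsf E$ project to geodesics of $\hat\gamma$. Let $(x,y)$ be $\lambda$ times normal coordinates for $\hat\gamma$ centered at $\Gamma$, chosen so that
\[
\mathsf C^\pm=\{x=0,\ \pm y\geq0\},\qquad \mathsf E^\pm=\{y=0,\ \pm x\geq0\}.
\]
These coordinates are defined for $R:=1+|x|+|y|\leq ck$, with $c>0$ fixed. In this region we identify $H_k$-invariant hypersurfaces with surfaces in $(x,y,\theta)$-space.

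The volume form of $\gamma$ is $f_1f_2\,dA_{\bar\gamma}\,d\phi\,d\theta$, and $|\nabla F|^2=|\nabla F|^2_{\bar\gamma}+|\nabla\theta|^2F_\theta^2$ for $H_k$-invariant $F$. By the coarea formula, the volume of an invariant hypersurface is a constant multiple of
\begin{equation}\label{eq:area}
\mathscr A=\int\Phi(x,y,n)\,d\mathscr H^2,\qquad
\Phi=\sqrt{\det(\hat\gamma_{ab})}\,\big(\hat\gamma^{ab}n_an_b+\omega^2n_\theta^2\big)^{1/2}.
\end{equation}
Here $n$ and $\mathscr H^2$ are the Euclidean unit normal and area of the surface, $a,b\in\{x,y\}$, the $\hat\gamma_{ab}$ are the coefficients of $\lambda^2\hat\gamma$, and $\omega=|\nabla\theta|/(\lambda V)$. We have
\begin{equation}\label{eq:coef}
\begin{aligned}
\hat\gamma_{ab}&=\delta_{ab}+O(R^2/k^2), &\partial\hat\gamma_{ab}&=O(R/k^2),\\
\omega&=1+O(R/k), &\partial\omega&=O(1/k),
\end{aligned}
\end{equation}
and all higher derivatives are $O(k^{-2})$.

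\begin{lemma}\label{lem:first}
Let $e\in\{e_x,e_y\}$, and let $\zeta$ be a function on the surface which is supported in $\{R\leq\sqrt k\}$ and locally depends only on $(x,y)$. Then
\[
\delta\mathscr A(\zeta e)=\int\langle\nabla\zeta,e\rangle\,d\mathscr H^2
+O\left(\int(|\zeta|+R|D\zeta|)\Big(\frac{n_\theta^2}{k}+\frac{R}{k^2}\Big)d\mathscr H^2\right),
\]
where $\nabla$ is the Euclidean tangential gradient.
\end{lemma}

\begin{proof}
For $Z=\zeta e$, the first variation of \eqref{eq:area} is the integral of
\[
Z^a\partial_a\Phi+\Phi\,\partial_aZ^a-n_b\,\partial_aZ^b\,\Phi_{n_a},\qquad a,b\in\{x,y\}.
\]
For the integrand $|n|$ this equals $\langle\nabla\zeta,e\rangle$. By \eqref{eq:coef}, the difference $\Phi-|n|$ and its derivatives in $n_x,n_y$ are $O(Rn_\theta^2/k+R^2/k^2)$, while its derivatives in $x,y$ are $O(n_\theta^2/k+R/k^2)$.
\end{proof}

\subsection{Jacobi fields on the halves}
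By strict stability, there is a unique $G$-invariant Jacobi field $j^\pm_{\mathsf C}$ on $\mathsf C^\pm$ equal to $1$ on $\Gamma$, and it is positive on the closed half. Let $\kappa_{\mathsf C}$ be the sum of the derivatives of $j^+_{\mathsf C}$ and $j^-_{\mathsf C}$ along the respective inward unit conormals of $\Gamma$. These functions are strictly superharmonic because $Ric>0$, so
\[
\kappa_{\mathsf C}>0.
\]
In case (E1) we define $j^\pm_{\mathsf E}$ and $\kappa_{\mathsf E}$ in the same way. Then $\kappa_{\mathsf E}\neq0$, since otherwise $j_{\mathsf E}^\pm$ would join to a Jacobi field on $\mathsf E$. All these functions solve ordinary differential equations, and we continue them slightly past $\Gamma$.

\subsection{Scherk's tower}
The surface
\[
\mathscr S=\{\sinh x\,\sinh y=\cos\theta\}\subset\R^2\times\R/2\pi\mathbb Z
\]
is embedded and minimal, and it is a sphere with four punctures. Outside its \textsl{core} $\{|x|,|y|\leq2\}$ it consists of four graphs, the \textsl{wings}. The two horizontal ones are given by
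\begin{equation}\label{eq:tail}
y=\operatorname{arcsinh}\frac{\cos\theta}{\sinh x}=\pm2e^{-|x|}\cos\theta+O(e^{-3|x|}),\qquad \pm x\geq 2,
\end{equation}
and the vertical ones are obtained by exchanging $x$ and $y$. The following fact is due to Montiel and Ros \cite{MR91}.

\begin{lemma}\label{lem:MR}
A bounded Jacobi field on $\mathscr S$ that is even in $\theta$ is a linear combination of $n_x$ and $n_y$.
\end{lemma}

\begin{proof}
The Gauss map is a conformal diffeomorphism onto $S^2$ minus four points, and it turns the Jacobi equation into $\Delta_{S^2}v+2v=0$. A bounded solution extends across the punctures, so it is a combination of $n_x,n_y,n_\theta$. The first two are even in $\theta$ and the third is odd.
\end{proof}

\section{Desingularization theory}\label{sec:desing}

We fix $N$ and a constant $K\geq1$, to be chosen in Section \ref{sec:bal}, and we let $k\to\infty$. In this section constants may depend on $N$ and $K$. Unless otherwise stated, geometric quantities refer to the rescaled metric $\lambda^2\gamma$. We set
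\[
\ell=\log k,\qquad \eta=k^{-3/4}.
\]

\subsection{The initial hypersurfaces}\label{subs:init}
The towers will be centered at points $(x_i,y_i)$, $1\leq i\leq N$. For $i<N$ we write
\[
d_i=x_{i+1}-x_i=\log(k/\ell)+\delta_i,\qquad s_i=\frac{y_{i+1}-y_i}{d_i},
\]
and we put $\bar x=\frac1N\sum x_i$. The parameters range in the box
\begin{equation}\label{eq:box}
|\bar x|\leq K,\qquad|\delta_i|\leq K,\qquad|y_1|\leq K,\qquad|s_i|\leq\eta.
\end{equation}
In case (E2) we take all $y_i=0$, so that only $\bar x$ and the $\delta_i$ vary. Note that
\begin{equation}\label{eq:xi}
x_i=\Big(i-\frac{N+1}{2}+o(1)\Big)\ell,\qquad e^{-d_i}=e^{-\delta_i}\frac{\ell}{k}.
\end{equation}
The $i$-th tower is
\[
\mathscr S_i=\{\sinh(x-x_i)\sinh(y-y_i)=(-1)^i\cos\theta\}.
\]
We write its horizontal wings as $y=y_i+a_i(x,\theta)$ and its vertical wings as $x=x_i+b_i(y,\theta)$.

Consider the normal graph in $(M,\gamma)$ of the function $(x_i/\lambda)j^\pm_{\mathsf C}$ over $\mathsf C^\pm$. It is $G$-invariant. Since $j^\pm_{\mathsf C}$ is a Jacobi field, its mean curvature in the rescaled metric is $O(\ell^2/k^3)$, together with its derivatives. For $|y|\leq4\sqrt k$ it has the form $x=p_i^\pm(y)$, where
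\[
p_i^\pm=x_iVj^\pm_{\mathsf C}+O(\ell^2/k),\qquad (p_i^\pm)'=x_i\,\partial_y(Vj^\pm_{\mathsf C})+O(\ell^2/k^2),
\]
and $Vj_{\mathsf C}^\pm$ is evaluated on $\{x=0\}$. The derivative of $V$ at $\Gamma$ cancels between the two halves. Hence, for $|y|,|\tilde y|\leq2k^{1/3}$,
\begin{equation}\label{eq:slopeC}
(p_i^\pm)'=O(\ell/k),\qquad (p_i^+)'(y)-(p_i^-)'(\tilde y)=\frac{\kappa_{\mathsf C}\,x_i}{\lambda}+o(1/k).
\end{equation}
In case (E1) we consider in the same way the graphs of $(y_N/\lambda)j^+_{\mathsf E}$ and $(y_1/\lambda)j^-_{\mathsf E}$, and write them as $y=q^\pm(x)$. Since $y_N-y_1=o(1)$, for $|x|,|\tilde x|\leq2k^{1/3}$ we get
\begin{equation}\label{eq:slopeE}
(q^\pm)'=O(1/k),\qquad (q^+)'(x)-(q^-)'(\tilde x)=\frac{\kappa_{\mathsf E}\,y_1}{\lambda}+o(1/k).
\end{equation}
In case (E2) we use $\mathsf E^\pm$ themselves, and $q^\pm=0$.

Let $\chi$ be a smooth function equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. The initial hypersurface $S$ is the union of the following pieces.
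\begin{itemize}
\item \textbf{The cores} of $\mathscr S_1,\dots,\mathscr S_N$.
\item \textbf{$2N$ vertical outer wings.} For $\varrho=\pm(y-y_i)\geq2$ we take
\[
x=x_i+\chi(\varrho)\,(p_i^\pm(y)-x_i)+\big(1-\chi(\varrho/\sqrt k)\big)\,b_i(y,\theta).
\]
For $\varrho\geq3\sqrt k$ this is the invariant graph over $\mathsf C^\pm$, which we follow up to its axis.
\item \textbf{Two horizontal outer wings.} These are defined by the analogous formula with $q^+,a_N,\varrho=x-x_N$ and with $q^-,a_1,\varrho=x_1-x$.
\item \textbf{$N-1$ bridges.} For $x_i+2\leq x\leq x_{i+1}-2$ put $\chi_-=\chi(x-x_i)$ and $\chi_+=\chi(x_{i+1}-x)$, and take
\begin{multline*}
y=\chi_-\chi_+\big(y_i+s_i(x-x_i)\big)+(1-\chi_-)y_i+(1-\chi_+)y_{i+1}\\
+\chi_+a_i+\chi_-a_{i+1}.
\end{multline*}
\end{itemize}
Since $j^\pm_{\mathsf C}>0$, vertical wings of different towers stay at distance at least $c\ell$ from each other. Thus $S$ is a closed, connected, embedded, $G_k$-invariant hypersurface. It has bounded geometry and a tubular neighborhood of uniform width. Near each core, $S$ converges to $\mathscr S\times\R\subset\R^4$, with the last factor along the orbits of $H_k$.

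In case (E2), $S$ is also invariant under the composition $\iota$ of $\sigma$ with $w\mapsto-w$. This isometry acts by $(x,y,\theta)\mapsto(x,-y,\theta+\pi)$ and reverses the normal of $S$. We call a function on $S$ \textsl{symmetric} if it is $G_k$-invariant and, in case (E2), odd under $\iota$. The mean curvature of the normal graph of a symmetric function is symmetric.

\subsection{Setting up the problem}
Let $r$ be one plus the distance in $S$ from the union of the cores, and let
\[
W=r^{-3}+(kr)^{-1}.
\]
Since $r\leq Ck$, we have $ck^{-2}\leq W\leq Cr^{-2}$. The second fundamental form of $S$ and its first few derivatives are bounded by $C\mu$, where $\mu=e^{-cr}+1/k$. Note that $\mu^2+\mu/r\leq CW$.

Write $|\cdot|_{m,p}$ for the $\mathcal C^{m,1/2}$ norm on the unit ball of $S$ centered at $p$. On symmetric functions we use the norms
\[
\|u\|_{X}=\sup|u|+\sup_p\,r(p)\,|\nabla u|_{1,p},\qquad
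\|f\|_{Y}=\sup_p\frac{|f|_{0,p}}{W(p)}.
\]

\begin{lemma}\label{lem:error}
The mean curvature of $S$ satisfies $\|H_S\|_Y\leq C\eta$.
\end{lemma}

\begin{proof}
All the estimates below also hold for derivatives. Within bounded distance of the $i$-th core, $S$ differs from $\mathscr S_i$ by $O(\eta+\ell^2/k)$, by \eqref{eq:box}--\eqref{eq:slopeE}. The coefficients in \eqref{eq:coef} differ there from the Euclidean ones by $O(\ell/k)$. Hence $H_S=O(\eta)$ in this region.

On the rest of an outer wing, for $\varrho\leq2\sqrt k$, the hypersurface is the graph of a sum $p+b$. Here $p$ is independent of $\theta$ and has derivatives $O(\ell/k)$, while $b=O(e^{-\varrho})$ solves the Euclidean minimal surface equation. By \eqref{eq:coef}, adding $b$ changes the mean curvature of the graph of $p$ by $O((\ell+\varrho)k^{-1}e^{-\varrho})$. The graph of $p$ has mean curvature $O(\ell^2/k^3)$. Both terms are $O(\eta W)$, and so is the error $O(e^{-\sqrt k})$ caused by cutting off $b$.

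On a bridge, the affine part has slope at most $\eta$ and mean curvature $O(\ell/k^2)$. Adding one tail changes the mean curvature by $O(\eta e^{-cr})$. The interaction of the two tails is cubic, so it contributes $O(e^{-d_i}e^{-cr})$. All these terms are $O(\eta W)$.
\end{proof}

Let $\chi_0\geq0$ be a smooth function of $(x,y)$, even in each variable, positive at the origin and supported in $(-2,2)^2$. On the $i$-th core we put
\[
\xi_i^a=\chi_0(x-x_i,y-y_i)\,n_a,
\]
and we extend it by zero. From now on, the index $a$ ranges over $\{x,y\}$ in case (E1) and takes only the value $x$ in case (E2). Then the $\xi_i^a$ are symmetric. In case (E2) the function $n_y$ is even under $\iota$, so it is excluded by symmetry.

\subsection{Solvability of the linear problem}

\begin{proposition}\label{pro:linear}
For large $k$ and each symmetric $f\in\mathcal C^{0,1/2}(S)$, there are a unique symmetric $u$ and unique constants $m_i^a$ such that
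\begin{equation}\label{eq:lin}
Ju=f+\sum_{i,a}m_i^a\xi_i^a,\qquad\int_Su\,\xi_i^a=0\quad\text{for all }i,a.
\end{equation}
Moreover $\|u\|_X+\sum|m_i^a|\leq C\|f\|_Y$, uniformly in $k$ and in the parameters.
\end{proposition}

\begin{proof}
The problem is Fredholm of index zero, so it is enough to prove the estimate.

\smallskip
\textsl{Step 1: reduction to a bound for $\sup|u|$.} Put $B=\sup|u|+\|f\|_Y$. Testing \eqref{eq:lin} against the $\xi_i^a$ gives $|m_i^a|\leq CB$. Hence
\begin{equation}\label{eq:lap}
|\Delta u|\leq CBW\leq CBr^{-2}.
\end{equation}
The ball of radius $c\,r(p)$ around a point $p$ of $S$ has bounded geometry once rescaled to unit size. The interior gradient estimate therefore gives $|\nabla u|\leq CB/r$. Schauder estimates for $u-u(p)$ on balls of fixed radius then yield $\|u\|_X\leq CB$.

Suppose that the proposition fails. Then there is a sequence of solutions, with $k\to\infty$, such that $\sup|u|=1$ and $\|f\|_Y\to0$. We shall show that $\sup|u|\to0$ along a subsequence.

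\smallskip
\textsl{Step 2: the towers.} Near the $i$-th core, $u$ converges to a bounded function $v$ on $\mathscr S$. It is even in $\theta$ and satisfies $|\nabla v|\leq C/r$ and
\[
Jv=\chi_0\sum_a m^an_a,\qquad\int v\,\chi_0n_a=0.
\]
Test the equation against $n_a$ times a cut-off function of unit slope placed far out on the wings. The error terms tend to zero as the cut-off recedes, because $\nabla v$ and $\nabla n_a$ do. The matrix $\int\chi_0n_an_b$ is positive definite, so $m^a=0$. Lemma \ref{lem:MR} and the orthogonality conditions now give $v=0$. Thus $u\to0$ uniformly within any fixed distance of the cores.

\smallskip
\textsl{Step 3: barriers.} Let $\varrho$ be the coordinate along an outer wing, as in Subsection \ref{subs:init}. Fix a small $\epsilon>0$ and let $\varrho_0$ be large. On $\{\varrho_0\leq\varrho\leq\epsilon k\}$ we have $\frac12\leq|\nabla\varrho|^2\leq2$ and $|\Delta\varrho|\leq C\mu$. Hence the positive function
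\[
\beta=\frac1{\varrho_0}-\frac1\varrho+\frac\varrho k\log\frac k\varrho
\]
satisfies $\Delta\beta\leq-cW$ there, with $c$ independent of $\varrho_0$. At $\varrho=\epsilon k$ it is at least $\epsilon\log(1/\epsilon)$. By \eqref{eq:lap}, Step 2 and the maximum principle,
\begin{equation}\label{eq:barrier}
|u|\leq o(1)+\frac C{\varrho_0}+C\frac\varrho k\log\frac k\varrho\qquad\text{for }\varrho_0\leq\varrho\leq\epsilon k,
\end{equation}
where $C$ does not depend on $\varrho_0$.

On a bridge we have $r\leq C\ell$, so $W\leq Cr^{-3}$. The same argument with the barrier
\[
\frac2{\varrho_0}-\frac1{x-x_i}-\frac1{x_{i+1}-x}
\]
gives $|u|\leq o(1)+C/\varrho_0$. Since $\varrho_0$ is arbitrary, $u\to0$ uniformly on the bridges.

\smallskip
\textsl{Step 4: the outer wings.} Return to the unscaled metric $\gamma$. An outer wing converges to one of the halves $\mathsf C^\pm,\mathsf E^\pm$, smoothly away from $\Gamma$. The right-hand side of the equation becomes $\lambda^2f$, and it tends to zero uniformly on compact sets disjoint from $\Gamma$, where $W\leq Ck^{-2}$. On such sets $u$ therefore converges uniformly to a Jacobi field.

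Every element of the identity component of $G$ is a limit of elements of $H_k$, so this Jacobi field is $G$-invariant. By \eqref{eq:barrier} it extends continuously by zero to $\Gamma$. It vanishes identically on $\mathsf C^\pm$ by strict stability, and on $\mathsf E^\pm$ in case (E1) by hypothesis. In case (E2) it vanishes on $\mathsf E^\pm$ because it is odd under $\iota$, which acts on $\mathsf E$ as an element of $G$. Together with \eqref{eq:barrier}, this shows that $u\to0$ uniformly on the outer wings. We have reached a contradiction.
\end{proof}

\subsection{The nonlinear problem}
Let $H(u)$ be the mean curvature of the normal graph of $u$ over $S$.

\begin{proposition}\label{pro:nonlinear}
For large $k$ and all parameters in \eqref{eq:box}, there are a symmetric function $u$ and constants $m_i^a$ such that
\[
H(u)=\sum_{i,a}m_i^a\xi_i^a,\qquad\|u\|_X\leq C\eta.
\]
They depend continuously on the parameters, and the graph $\Sigma$ of $u$ is embedded.
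\end{proposition}

\begin{proof}
Write $H(u)=H_S+Ju+Q(u)$. In Fermi coordinates around $S$, each term of $Q$ is at least quadratic in $u$ and is of one of three kinds:
\begin{itemize}
\item it contains three factors among $\nabla u$ and $\nabla^2u$;
\item it contains one such factor and a coefficient of size $O(\mu)$;
\item it has a coefficient of size $O(\mu^2)$.
\end{itemize}
Here we use that the ambient curvature and its derivatives are $O(k^{-2})$. Since $r^{-3}+\mu/r+\mu^2\leq CW$, for $u,v$ small in $X$ we obtain
\[
\|Q(u)-Q(v)\|_Y\leq C\big(\|u\|_X+\|v\|_X\big)\|u-v\|_X.
\]
Consider the map that sends $u$ to the solution of \eqref{eq:lin} with $f=-H_S-Q(u)$. By Lemma \ref{lem:error} and Proposition \ref{pro:linear}, it is a contraction of a ball of radius $C\eta$ in $X$. Its fixed point solves the equation.

For fixed $k$, the hypersurfaces $S$ form a smooth equivariant family, so the fixed point depends continuously on the parameters. Its graph lies in the tubular neighborhood of $S$, and hence it is embedded.
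\end{proof}

\section{Balancing}\label{sec:bal}

We now choose the parameters so that all the $m_i^a$ vanish. In this section, $o(\cdot)$ refers to $k\to\infty$ with $K$ fixed, uniformly in the box \eqref{eq:box}. The symbol $O_*(1/k)$ denotes a quantity bounded by $C_*/k$ for large $k$, where $C_*$ is \textsl{independent of $K$}.

\subsection{The forces}
Let $\zeta_i$ be a cut-off function on $\Sigma$ which equals $1$ near the $i$-th core. Along each wing or bridge leaving that core, it is a function of the coordinate $x$ or $y$ along that piece, and it drops to $0$ on an interval of length one. This interval is placed at $\varrho=k^{1/3}$ on outer wings and at the midpoint on bridges. We arrange that $\zeta_i+\zeta_{i+1}=1$ on the $i$-th bridge. Define
\[
F_j^a=-\frac1{2\pi}\,\delta\mathscr A\big((\zeta_1+\dots+\zeta_j)\,e_a\big),\qquad 1\leq j\leq N.
\]
The mean curvature of $\Sigma$ is supported near the cores. Up to a nonzero constant factor, the first variation formula therefore gives
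\[
\delta\mathscr A(\zeta_ie_a)=\sum_b\Big(\int_{\mathscr S}\chi_0n_an_b+o(1)\Big)m_i^b.
\]
Thus \textsl{$\Sigma$ is minimal if all the $F_j^a$ vanish.}

\begin{lemma}\label{lem:forces}
For $j<N$ we have
\begin{align}
F_j^x&=4e^{-d_j}+\frac{\kappa_{\mathsf C}}\lambda\sum_{i\leq j}x_i+O_*(1/k),\label{eq:F1}\\
F_N^x&=\frac{N\kappa_{\mathsf C}}\lambda\,\bar x+O_*(1/k).\label{eq:F2}
\end{align}
In case (E1) we also have
\begin{equation}\label{eq:F3}
F_j^y=s_j+o(\eta)\quad(j<N),\qquad F_N^y=\frac{\kappa_{\mathsf E}}\lambda\,y_1+O_*(1/k).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:first} with $\zeta=\zeta_1+\dots+\zeta_j$. On the support of $\zeta$ we have $R\leq2k^{1/3}$ and $|n_\theta|\leq C(e^{-cr}+\eta/r)$. Consequently
\[
\int\zeta n_\theta^2\leq N\int_{\mathscr S}n_\theta^2+o(1),
\]
and the other error terms in that lemma are $o(1/k)$. The total error is thus $O_*(1/k)$.

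It remains to evaluate $\int\langle\nabla\zeta,e_a\rangle$ on the strips where $\zeta$ varies. On such a strip $\Sigma$ is a graph, say $y=U(x,\theta)$, and
\begin{equation}\label{eq:flux}
\begin{aligned}
\langle\nabla\zeta,e_x\rangle\,d\mathscr H^2&=\zeta'\frac{1+U_\theta^2}{\sqrt{1+|DU|^2}}\,dx\,d\theta,\\
\langle\nabla\zeta,e_y\rangle\,d\mathscr H^2&=\zeta'\frac{U_x}{\sqrt{1+|DU|^2}}\,dx\,d\theta.
\end{aligned}
\end{equation}
On vertical wings the roles of $x$ and $y$ are exchanged. We call the first quotient in \eqref{eq:flux} the \textsl{tension} and the second the \textsl{slope}. By Proposition \ref{pro:nonlinear}, $DU$ differs by $O(\eta/r)$ from the gradient of the function that defines $S$.

On an outer wing the strip lies at $r\sim k^{1/3}$, where $\eta/r=O(k^{-13/12})$. Hence the tension is $1+o(1/k)$, and the slope is $(p_i^\pm)'+o(1/k)$ or $(q^\pm)'+o(1/k)$.

Near the midpoint of the $j$-th bridge, \eqref{eq:tail} gives
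\[
U_x=s_j+(B-A)\cos\theta+O(\eta/\ell),\qquad U_\theta=-(A+B)\sin\theta+O(\eta/\ell),
\]
where
\[
A=2(-1)^je^{-(x-x_j)},\qquad B=2(-1)^je^{x-x_{j+1}}.
\]
The signs of $A$ and $B$ agree because the phases of the towers alternate. Both are $O(\sqrt{\ell/k})$. The tension equals $1+\frac12(U_\theta^2-U_x^2)+O(|DU|^4)$, and $\eta\sqrt{\ell/k}=o(1/k)$. So its average over $\theta$ is
\[
1+\tfrac14\big((A+B)^2-(B-A)^2\big)+o(1/k)=1+4e^{-d_j}+o(1/k).
\]
The average of the slope is $s_j+o(\eta)$.

We now add up the contributions. The function $\zeta$ rises from $0$ to $1$ on the left outer wing and on the lower wings of the first $j$ towers. It falls on their upper wings, and also on the $j$-th bridge if $j<N$, or on the right outer wing if $j=N$.

For $a=x$, the horizontal strips contribute the difference of two tensions. This is $4e^{-d_j}+o(1/k)$ if $j<N$, and $o(1/k)$ if $j=N$. The vertical strips contribute $\sum_{i\leq j}\big((p_i^+)'-(p_i^-)'\big)+o(1/k)$, and \eqref{eq:slopeC} gives \eqref{eq:F1} and \eqref{eq:F2}.

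For $a=y$, the tensions of the upper and lower wings cancel up to $o(1/k)$. The horizontal strips contribute the difference of two slopes, and \eqref{eq:slopeE} gives \eqref{eq:F3}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:glue}}
By \eqref{eq:xi}, $\sum_{i\leq j}x_i=-\big(\frac12j(N-j)+o(1)\big)\ell$. Hence, for $j<N$, equation \eqref{eq:F1} reads
\[
\frac k\ell\,F_j^x=4e^{-\delta_j}-c_j+o(1),\qquad c_j=\tfrac12\,\kappa_{\mathsf C}\,f_1(\Gamma)\,j(N-j)>0.
\]
Choose $K$ so that $4e^{-K}<c_j<4e^K$ for all $j<N$. We also take $K$ so large that the leading terms of $F_N^x$ at $|\bar x|=K$, and of $F_N^y$ at $|y_1|=K$, are at least twice the error $C_*/k$. This is possible because $\kappa_{\mathsf C}$ and $\kappa_{\mathsf E}$ are nonzero.

Pair the functions $F_j^x,F_N^x,F_j^y,F_N^y$ with the parameters $\delta_j,\bar x,s_j,y_1$, respectively. In case (E2) only the first two kinds occur. For large $k$, each function has opposite signs on the two faces of the box \eqref{eq:box} where its parameter is extremal. By the Poincar\'e--Miranda theorem, the functions have a common zero. The corresponding hypersurface $\Sigma_{N,k}$ is embedded and minimal, and it is smooth by elliptic regularity.

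In the metric $\gamma$, the $2N$ vertical wings converge to $N$ copies of $\mathsf C$, and the two horizontal outer wings converge to $\mathsf E$. The cores and bridges have volume $O(\ell/k)$. Hence $\Sigma_{N,k}\to\mathsf E+N\mathsf C$. \qed

\section{Topology and proofs of the main theorems}\label{sec:top}

\subsection{The topology of the desingularizations}
Call an outer wing \textsl{exceptional} if its axis lies in $\{z=0\}$. The other outer wings have their axis in $\{w=0\}$.

\begin{lemma}\label{lem:top}
The circle $H_k$ acts on $\Sigma_{N,k}$ without fixed points, and the quotient is a two-sphere. Moreover:
\begin{enumerate}
\item if exactly one outer wing is exceptional, then $\Sigma_{N,k}$ is diffeomorphic to $S^3$;
\item if the exceptional wings are exactly the two horizontal ones and $N$ is even, then $\Sigma_{N,k}$ is diffeomorphic to $S^1\times S^2$.
\end{enumerate}
\end{lemma}

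\begin{proof}
We may work with $S$, which is equivariantly isotopic to $\Sigma_{N,k}$. It does not meet the fixed set $\{z=w=0\}$. In the quotient by $H_k$, each core is a sphere with four holes, each bridge is an annulus, and each outer wing is a disc. The cores are joined in a chain, so the quotient is a sphere.

From each exceptional wing remove a $G$-invariant solid torus around its axis. Its meridians are the $\phi$-circles. Call the remainder $S'$. On $S'$ we have $z\neq0$, so the equivariant map $\phi:S'\to S^1$ gives $S'\cong P\times H_k$, where $P=S'\cap\{\phi=0\}$. The surface $P$ is a sphere with one hole for each exceptional wing, and its boundary components are $\psi$-circles.

In case (1), $P$ is a disc, so $S'$ is a solid torus whose meridian is a $\psi$-circle. This curve meets the meridian of the removed solid torus exactly once. Hence $S\cong S^3$.

In case (2), $P$ is an annulus and $S'\cong T^2\times[0,1]$. The normal of a Scherk tower points in opposite directions on its two horizontal wings. Since $N$ is even, the normal of $S$ points in the same direction on the two horizontal outer wings. Thus $P$ can be oriented by $dx\wedge d\theta$ on both of them, and its two boundary circles, oriented by $\psi$, are homologous. At either end, the class of a $\phi$-circle is that of an $H_k$-orbit minus $k$ times that of a $\psi$-circle. The two meridians are therefore homologous in $S'$, and $S\cong S^1\times S^2$.
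\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Consider metrics on $S^4$ that are invariant under $O(2)\times O(3)$, acting on $z$ and $(w,t)$. We write them as
\[
\gamma=d\rho^2+f(\rho)^2d\phi^2+h(\rho)^2\gamma_{S^2}.
\]
Let $\rho_0$ be a critical point of $fh^2$, and set
\[
\mathsf C=\{\rho=\rho_0\}\cong S^1\times S^2,\qquad\mathsf E=\{t=0\}.
\]
These are minimal hypersurfaces that meet orthogonally along one principal orbit, and (E2) holds with $\sigma:t\mapsto-t$.

The potential in the Jacobi operator of $\mathsf C$ is the constant $-(\log fh^2)''(\rho_0)$. The first Dirichlet eigenvalue of the Laplacian on either half of $\mathsf C$ is $2/h(\rho_0)^2$. Since $f'/f=-2h'/h$ at $\rho_0$, a metric with $Ric>0$ yields an admissible pair as soon as
\begin{equation}\label{eq:crit}
-h^2(\log fh^2)''=6(h')^2-h^2\Big(\frac{f''}f+2\frac{h''}h\Big)<2\qquad\text{at }\rho_0.
\end{equation}
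Both axes of $\mathsf C$ lie in $\{w=0\}$, and exactly one axis of $\mathsf E$ lies in $\{z=0\}$. By Theorem \ref{thm:glue} and Lemma \ref{lem:top}(1), the hypersurfaces $\Sigma_{N,k}$ are then embedded minimal hyperspheres. Their volumes tend to $\mathscr H^3(\mathsf E)+N\mathscr H^3(\mathsf C)$ as $k\to\infty$, and $N$ is arbitrary. It remains to verify \eqref{eq:crit}.

The ellipsoid has positive sectional curvature and is given by
\[
f=a\sin\tau,\qquad h=\cos\tau,\qquad d\rho^2=(a^2\cos^2\tau+\sin^2\tau)\,d\tau^2.
\]
The critical point is at $\sin^2\tau=1/3$, where
\[
h^2=\frac23,\qquad (h')^2=\frac1{2a^2+1},\qquad-(\log fh^2)''=\frac{18}{2a^2+1}.
\]
So \eqref{eq:crit} holds precisely when $a^2>5/2$. This proves the first assertion.

For the second, start from an ellipsoid with $a>1$ as close to $1$ as we wish. It satisfies $6h'(\rho_0)^2<2$. On $(\rho_0-\epsilon,\rho_0+\epsilon)$, replace $f''$ and $h''$ by smooth negative functions with the following properties:
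\begin{itemize}
\item they are bounded independently of $\epsilon$, and agree with the old ones near the endpoints;
\item they have the same zeroth and first moments as the old ones on each half of the interval;
\item their values at $\rho_0$ are so close to zero that \eqref{eq:crit} holds.
\end{itemize}
For this it suffices to damp $f''$ and $h''$ on a much shorter interval around $\rho_0$, and to restore the moments by small corrections elsewhere.

The new functions $f,h$ agree with the old ones outside the interval, and to first order at $\rho_0$. They converge to the old ones in $\mathcal C^{1,\alpha}$ as $\epsilon\to0$. The curvature operator of $\gamma$ is diagonal, with entries
\[
-\frac{f''}f,\qquad-\frac{h''}h,\qquad-\frac{f'h'}{fh},\qquad\frac{1-(h')^2}{h^2}.
\]
The first two are positive by construction, and the last two remain positive for small $\epsilon$. \qed

\subsection{Proof of Theorem \ref{thm:main2}}
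(1) In the round $S^4$ we exchange the roles of the two hypersurfaces and take
\[
\mathsf C=\{t=0\},\qquad\mathsf E=\{|z|^2=1/3\}.
\]
The halves of $\mathsf C$ are $\{|w|^2\leq2/3\}$ and $\{|z|^2\leq1/3\}$. For a function of $s=|w|^2$, or of $s=|z|^2$, the Jacobi equation on $\mathsf C$ reads
\[
s(1-s)j''+(1-2s)j'+\tfrac34j=0.
\]
Its regular solution is $j=1-\sum_{m\geq1}\alpha_ms^m$, where
\[
\alpha_1=\frac34,\qquad\alpha_2=\frac{15}{64},\qquad
\frac{\alpha_{m+1}}{\alpha_m}=\frac{(m-\frac12)(m+\frac32)}{(m+1)^2}\in(0,1).
\]
For $s\leq2/3$ we get $j\geq1-\frac12-\frac{15}{64}\cdot\frac49\cdot3=\frac3{16}>0$. Thus both halves are strictly stable.

On $G$-invariant functions, the Jacobi operator of $\mathsf E=S^1(\sqrt{1/3})\times S^2(\sqrt{2/3})$ is $\frac32(\Delta_{S^2}+4)$. The number $4$ is not an eigenvalue of the unit two-sphere, and hence not a Dirichlet eigenvalue of its hemispheres. So (E1) holds, and Theorem \ref{thm:glue} applies.

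Let $N$ be odd. The arc $\{z=0,\ w>0\}$ joins the poles $t=\pm1$ and crosses the initial hypersurface transversally $N$ times, once on each exceptional wing. Hence $\Sigma=\Sigma_{N,k}$ separates the poles. In their complement $\Omega$, it is therefore homologous to the equator, up to sign.

Let $\vartheta$ be an invariant one-form on $\Omega$ which takes the value $1$ on the generator of $H_k$. The form $d\vartheta$ is basic and the quotient is three-dimensional, so $d\vartheta\wedge d\vartheta=0$. By Stokes' theorem,
\[
\int_\Sigma\vartheta\wedge d\vartheta=\pm\int_{\{t=0\}}\vartheta\wedge d\vartheta=\pm\frac{4\pi^2}{k}\neq0.
\]
So the Seifert fibration of $\Sigma$ has nonzero real Euler class. Its base is a sphere by Lemma \ref{lem:top}, and the Gysin sequence gives $H^1(\Sigma;\R)=0$. As $\Sigma$ is orientable, it is a rational homology sphere. Its volume tends to $\mathscr H^3(\mathsf E)+2\pi^2N$ as $k\to\infty$.

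\smallskip
(2) In $S^2\times S^2$ take the totally geodesic hypersurfaces $\mathsf C=\{t_1=0\}$ and $\mathsf E=\{t_2=0\}$. The Jacobi operator of $\mathsf C$ is $\Delta+1$, and the first Dirichlet eigenvalue of the Laplacian on its halves is $2$. Condition (E2) holds with $\sigma:t_2\mapsto-t_2$. The axes of $\mathsf C$ lie in $\{w=0\}$ and those of $\mathsf E$ in $\{z=0\}$. The conclusion follows from Theorem \ref{thm:glue} and Lemma \ref{lem:top}(2), by taking $N$ even and arbitrarily large. \qed

\section{Concluding remarks}\label{sec:concl}

We end with three remarks.

\begin{enumerate}
\item For fixed $N$, the hypersurfaces $\Sigma_{N,k}$ have bounded volume and a singular limit. By Sharp's compactness theorem \cite{Sha17}, their Morse indices diverge as $k\to\infty$. Each metric of Theorem \ref{thm:main} therefore carries embedded minimal hyperspheres of arbitrarily large index near every one of the volume levels $\mathscr H^3(\mathsf E)+N\mathscr H^3(\mathsf C)$. The phenomenon of \cite{Car15} thus occurs at infinitely many levels in a single manifold.

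\item Taking products with a round $S^m$, $m\geq2$, shows that the diffeomorphism type does not bound the volume in certain closed manifolds of positive Ricci curvature in every dimension at least six.

\item For the round metric the left-hand side of \eqref{eq:crit} equals $4$, so our construction of hyperspheres does not apply to it or to its $\mathcal C^2$-small perturbations. The following problems remain open.
\begin{enumerate}
\item Is the volume of embedded minimal hyperspheres in the round $S^4$ bounded?
\item Is there an open set of metrics of positive Ricci curvature on $S^4$, with no symmetry assumption, for which the conclusion of Theorem \ref{thm:main} holds?
\end{enumerate}
\end{enumerate}

\end{document}
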